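\documentclass[11pt,oneside]{amsart}
\usepackage[margin=25mm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[equation]{Remark}
\newtheorem{definition}[equation]{Definition}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cK}{\mathcal{K}}

\begin{document}
\title{The sharp restriction exponent for Piatetski--Shapiro primes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For $1<c\le 12/11$ we prove that the $\ell^2\to L^r$ restriction estimate for the integers $\lfloor n^c\rfloor$, and for the primes of this form, holds when $r>6-4/c$ and fails when $r<6-4/c$. We also find the sharp exponent for a two-parameter family of thin sets, and we enlarge the range of the Hardy--Littlewood majorant property. The main step is a large values estimate for the frequencies $n^\alpha$ and $\log n$ which passes the classical threshold $\sigma=3/4$ without using multiplicativity. It determines, up to a factor $X^{o(1)}$, every $\ell^2\to L^r[0,T]$ norm with $r\ge2$ for Dirichlet polynomials of length $X$ when $X\le T\le X^{12/11}$.
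\end{abstract}
\maketitle

\section{Introduction}
We say that a set $A\subseteq\NN$ satisfies the restriction estimate at an exponent $r\ge2$ if
\begin{equation}\label{rest}
\Big\|\sum_{n\in A\cap[N]}a_ne(n\xi)\Big\|_{L^r(\TT)}\lesssim N^{-1/r}|A\cap[N]|^{1/2}\|a\|_{2}
\end{equation}
for all $N$ and all complex sequences $a$. Bourgain \cite{B89} proved this for the primes and every $r>2$, and Green \cite{Green} made it the basis of his proof of Roth's theorem in the primes.

For $c>1$ let $\NN_c=\{\lfloor m^c\rfloor:m\in\NN\}$ and $\PP_c=\PP\cap\NN_c$. Piatetski--Shapiro \cite{PS} counted these primes for $c<12/11$, and Rivat and Wu \cite{RW} showed that
\begin{equation}\label{count}
|\PP_c\cap[N]|\gtrsim N^{1/c}/\log N\qquad\text{for }1<c<243/205\text{ and large }N.
\end{equation}
Mirek \cite{Mirek} proved the first restriction theorem for $\PP_c$, for $c<16/15$. Krause, Mirek and Trojan \cite{KMT} treated a wider class of thin sets of integers, and Daskalakis \cite{Das} treated the primes in those sets. The best exponent for $\PP_c$ that we know of is due to Sun, Du and Pan \cite{SDP}, who obtained $r>2+\frac{4(c-1)}{2-c}$ for bounded coefficients. All these proofs rest on pointwise Fourier decay and the Tomas--Stein argument. Our first result identifies the correct exponent.

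\begin{theorem}[Sharp restriction theorem for $\PP_c$]\label{T1}
Let $1<c\le12/11$ and let $A$ be $\NN_c$ or $\PP_c$. Then \eqref{rest} holds for $r>6-4/c$ and fails for $2\le r<6-4/c$.
\end{theorem}

This is a special case of a result about the following sets.

\begin{definition}
Fix $1/2<\gamma_1\le\gamma_2<1$ and $C_0\ge1$. Let
\[
B=\{\,n\in\NN:\|n^{\gamma_1}\|\le C_0n^{\gamma_2-1}\,\},\qquad \PP_B=\PP\cap B,
\]
and put
\[
\tau=1+\frac{1-\gamma_2}{\gamma_1},\qquad r_*=r_*(\tau)=2+\frac{4(\tau-1)}{\min\{\tau,12/11\}}.
\]
\end{definition}

The set $B$ contains the sets $B_\pm$ of \cite{KMT,Das} attached to the functions $x^{\gamma_1}$ and $x^{\gamma_2}$, once $C_0$ is large. If $\gamma_1=\gamma_2=1/c$, then $\NN_c\subseteq B$ and $\tau=c$. For $\tau\le12/11$ we have $r_*=6-4/\tau$.

\begin{theorem}[Restriction theorem for $B$ and $\PP_B$]\label{T2}
Suppose that $\tau\le14/11$.
\begin{itemize}
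\item[i)] For every $r>r_*$ and $N\ge2$,
\begin{align*}
\Big\|\sum_{n\in B\cap[N]}a_ne(n\xi)\Big\|_{L^r(\TT)}&\lesssim N^{\gamma_2/2-1/r}\|a\|_2,\\
\Big\|\sum_{p\in \PP_B\cap[N]}a_pe(p\xi)\Big\|_{L^r(\TT)}&\lesssim N^{\gamma_2/2-1/r}(\log N)^{-1/2}\|a\|_2.
\end{align*}
\item[ii)] Suppose that $\tau\le12/11$ and that $A\subseteq B$ satisfies $|A\cap[N]|=N^{\gamma_2-o(1)}$. Then for every $r\ge2$,
\[
\sup_{\|a\|_2=1}\Big\|\sum_{n\in A\cap[N]}a_ne(n\xi)\Big\|_{L^r(\TT)}
=N^{o(1)}\max\Big\{N^{\frac{\gamma_2}2-\frac1r},\,N^{(\gamma_2-\frac{\tau\gamma_1}2)(\frac12-\frac1r)}\Big\}.
\]
The second term is the larger one exactly when $r<6-4/\tau$.
\end{itemize}
\end{theorem}

Theorem~\ref{T1} follows from Theorem~\ref{T2} and \eqref{count}. For comparison, the exponent obtained for $\PP_{B_\pm}$ in \cite{Das} is $2+\frac{62(1-\gamma_2)}{16\gamma_1+17\gamma_2-32}$. We also obtain the following consequence.

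\begin{theorem}[Hardy--Littlewood majorant property]\label{T3}
Let $\tau\le14/11$ and $r>r_*$. Suppose that, for large $N$, either $A\subseteq B$ and $|A\cap[N]|\gtrsim N^{\gamma_2}$, or $A\subseteq\PP_B$ and $|A\cap[N]|\gtrsim N^{\gamma_2}/\log N$. Then for $|a_n|\le1$,
\[
\Big\|\sum_{n\in A\cap[N]}a_ne(n\xi)\Big\|_{L^r(\TT)}\lesssim\Big\|\sum_{n\in A\cap[N]}e(n\xi)\Big\|_{L^r(\TT)}.
\]
In particular this holds for $A=\PP_c$ whenever $1<c<243/205$ and $r>r_*(c)$.
\end{theorem}

\begin{remark}
We prove sharpness only for the restriction estimate, and only for $\tau\le12/11$. We do not decide whether \eqref{rest} holds at the endpoint without a factor $N^{o(1)}$. Nor do we settle the majorant problem for $2<r\le r_*$, which is an analogue of Montgomery's conjecture on Dirichlet polynomials. The slowly varying factors allowed in \cite{Mirek,KMT,Das} are not treated here.
\end{remark}

All three theorems come from the next estimate, whose proof is completed in the last section. Fix $\alpha\in\RR\setminus\{1/2,1\}$. Let $\varphi(x)=x^\alpha/\alpha$ if $\alpha\neq0$ and $\varphi(x)=\log x$ if $\alpha=0$, and write
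\begin{equation}\label{deff}
f(t)=\sum_{X\le n\le2X}a_ne\big(t\varphi(n/X)\big).
\end{equation}

\begin{lemma}[Main Lemma]\label{ML}
Let $2\le X\le T\le X^{12/11}$, and let $W$ be a measurable subset of an interval of length $T$. Then for every $\varepsilon>0$,
\[
\int_W|f(t)|^2dt\lesssim_{\varepsilon}X^\varepsilon\Big(X+T^{1/2}(X|W|)^{1/3}\Big)\|a\|_2^2.
\]
\end{lemma}

Suppose that $\|a\|_2^2\le X$ and $T=X^\tau$ with $\tau>1$. The lemma shows that the set of $t\in[0,T]$ with $|f(t)|>X^\sigma$ has measure $\lesssim X^\varepsilon(X^{2-2\sigma}+T^{3/4}X^{2-3\sigma})$. This improves on orthogonality as soon as $\sigma>1-\tau/4$.

The classical method of Hal\'asz, Montgomery and Huxley \cite[Chapter 9]{IK} needs $\sigma>3/4$, which corresponds to $r>2+4(c-1)$ in Theorem~\ref{T1}. No argument using only the sizes of $\varphi'$ and $\varphi''$ can do better. Indeed, there is a known example with $\alpha=1/2$. If $a$ is the indicator of the squares, then $|f|\gtrsim X^{1/2}$ on a set of measure $\simeq TX^{-1/2}$, and the conclusion of Lemma~\ref{ML} fails. Guth and Maynard \cite{GM} passed the threshold $3/4$ for $\varphi=\log$ and $|a_n|\le1$, using properties special to the frequencies $\log n$. Our argument is different, and we claim no new zero density estimate.

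Montgomery's original large values conjecture was stated for $\ell^2$-normalized coefficients. Bourgain \cite{B91} disproved it by taking $a$ supported on a short interval; see \cite[Section 3]{Guth}. Lemma~\ref{ML} implies that, in our range, his example and the peak at $t=0$ are the only obstructions. For $\alpha=0$ the following is a statement about Dirichlet polynomials.

\begin{theorem}\label{T4}
For $X\le T\le X^{12/11}$ and fixed $r\ge2$,
\[
\sup_{\|a\|_2=1}\int_0^T|f(t)|^rdt=X^{o(1)}\Big(X^{r/2}+T\big(XT^{-1/2}\big)^{r/2-1}\Big).
\]
\end{theorem}

We now describe the strategy. In Section~\ref{S2} we deduce the theorems from the Main Lemma. To prove the lemma, we cut $[0,T]$ into cells of length $T^{1/2}$ and distinguish two cases.

In Section~\ref{S3} the set $W$ meets few cells. Short pieces of $f$ are essentially periodic in modulus, so the problem becomes one of counting arithmetic progressions that visit these cells often. This point of view comes from Bourgain \cite{B91} and from Fu, Guth and Maldague \cite{FGM}. We count the progressions by using a variance bound at one scale, selected by a stopping time, and a two-point bound below that scale. The variance bound is in the spirit of the high--low method of \cite{GSW}.

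In Section~\ref{S4} the set $W$ meets many cells, and so has little mass in each. As in \cite{GM}, we apply Poisson summation and bound an operator norm by a trace. Here the trace is of fourth order, and we estimate it by the decoupling theorem of Bourgain and Demeter \cite{BD}. The curvature needed for this is present exactly when $\alpha\ne1/2$.

\subsection{Notation}
We write $e(x)=e^{2\pi ix}$ and $[N]=\{1,\dots,N\}$, and $\|x\|$ is the distance from $x$ to $\ZZ$. The symbol $|\cdot|$ denotes cardinality or Lebesgue measure. We write $Y\lesssim Z$ if $Y\le CZ$, and $Y\simeq Z$ if $Y\lesssim Z\lesssim Y$. Constants may depend on $\alpha,\gamma_1,\gamma_2,C_0$ and on Lebesgue exponents, and $c_0$ denotes a sufficiently small positive constant. We write $Y\lessapprox Z$ if $Y\lesssim_\varepsilon X^\varepsilon Z$ for every $\varepsilon>0$. We may always assume that $X$ and $N$ are large. For $g\in L^1(\TT)$ we put $\check g(n)=\int_\TT g(\xi)e(n\xi)d\xi$.

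\section{Restriction theorem for the sets $B$ and $\PP_B$}\label{S2}
In this section we assume Lemma~\ref{ML} and prove Theorems~\ref{T4}, \ref{T2} and \ref{T3}. Recall from \cite{MV} that if the real numbers $\lambda_j$ are $\delta$-separated and $J$ is an interval, then
\begin{equation}\label{MVT}
\int_J\Big|\sum_jz_je(\lambda_jt)\Big|^2dt\le(|J|+\delta^{-1})\sum_j|z_j|^2.
\end{equation}
For $f$ as in \eqref{deff}, define
\[
\cQ(W)=\sup_{\|a\|_2=1}\int_W|f(t)|^2dt.
\]
This quantity is monotone, subadditive and invariant under translations of $W$. If $W$ lies in an interval of length $T\ge X$, then
\begin{equation}\label{classical}
\cQ(W)\lesssim X|W|,\qquad \cQ(W)\lesssim T,\qquad \cQ(W)\lesssim X+T^{1/2}|W|.
\end{equation}
The first bound is the Cauchy--Schwarz inequality, and the second follows from \eqref{MVT}. The third is the Hal\'asz--Montgomery bound. We recall its proof after \eqref{Bprocess}.

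\begin{lemma}\label{crit}
Let $T=X^\tau$ with $1\le\tau\le14/11$. Then $\|f\|_{L^{r_*}[0,T]}\lessapprox X^{1/2}\|a\|_2$. Consequently, if $W$ lies in an interval of length $O(T)$, then
\begin{equation}\label{Qcrit}
\cQ(W)\lessapprox X|W|^{1-2/r_*}.
\end{equation}
\end{lemma}

\begin{proof}
Let $\|a\|_2=1$, $P=T/X$, $T_0=\min\{T,X^{12/11}\}$ and $q=r_*/2-1$. Then $0\le q\le1/2$ and $P=T_0^{q/2}$. For $1/2\le Y\le T_0^{1/2}$ let $W=\{t\in[0,T]:|f(t)|^2>X/Y\}$. We claim that $|W|\lessapprox Y^{1+q}$.

If $Y\le c_0XT^{-1/2}$, the last bound in \eqref{classical} gives $|W|\lesssim Y$. So we may assume that $Y\gtrsim X^{4/11}$. Cover $[0,T]$ by $O(T/T_0)$ intervals of length $T_0$, and let $W'$ be the part of $W$ in one of them. Lemma~\ref{ML} gives
\[
|W'|X/Y\lessapprox X+T_0^{1/2}(X|W'|)^{1/3},
\]
and hence $|W'|\lessapprox Y+Y^{3/2}T_0^{3/4}/X$. Therefore
\[
|W|\lessapprox Y\Big(T/T_0+P\big(YT_0^{-1/2}\big)^{1/2}\Big).
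\]
The second term in the bracket is at most $P(YT_0^{-1/2})^q=Y^q$. The first term equals $1$ if $T=T_0$. Otherwise it equals $PX^{-1/11}$, which is at most a constant times the second because $Y\gtrsim X^{4/11}$. This proves the claim.

Since $|f|^2\le2X$, there are $O(\log X)$ dyadic level sets of $|f|^2$ above $XT_0^{-1/2}$. Each contributes $\lessapprox X^{1+q}$ to $\int_0^T|f|^{r_*}$. The remaining $t$ contribute $\lesssim T(XT_0^{-1/2})^q=X^{1+q}$. This proves the first assertion, and \eqref{Qcrit} follows by H\"older's inequality.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T4}]
The two terms in the statement agree at $r=r_*$. The upper bound therefore follows from H\"older's inequality, Lemma~\ref{crit}, and the bounds $\int_0^T|f|^2\lesssim T$ and $|f|^2\le2X$.

Constant coefficients and $t\in[0,c_0]$ give the lower bound $X^{r/2}$. For the other term, let $L=\lfloor c_0XT^{-1/2}\rfloor$ and take $a_n=L^{-1/2}$ on $L$ consecutive integers starting at $n_0$. Put $\omega=\varphi'(n_0/X)/X$. By Taylor's formula, $|f(t)|\gtrsim L^{1/2}$ for all $t\in[0,T]$ with $\|\omega t\|\le c_0/L$. These $t$ form a set of measure $\gtrsim T/L$.
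\end{proof}

\begin{proof}[Proof of Theorem~\ref{T2}]
We have $r_*\ge2+4(1-\gamma_2)>2/\gamma_2$, so the bounds in i) can be summed over dyadic ranges. It is thus enough to treat
\[
F(\xi)=\sum_{n\in S}a_ne(n\xi),\qquad\|a\|_2=1,
\]
where either $S=B\cap(N/2,N]$ and $D=N^{\gamma_2}$, or $S=\PP_B\cap(N/2,N]$ and $D=N^{\gamma_2}/\log N$. We must show that $\|F\|_r\lesssim D^{1/2}N^{-1/r}$.

Put $c=1/\gamma_1$, $X=(N/2)^{\gamma_1}-1$ and $H=\lceil CN^{\gamma_2-\gamma_1}\rceil$, with $C$ large. Then $X^\tau\simeq N/H$. By the mean value theorem, every $n\in B\cap(N/2,N]$ can be written as
\begin{equation}\label{repr}
n=\lfloor m^c\rfloor+j,\qquad X\le m\le2X,\quad|j|\le H.
\end{equation}

\emph{Step 1: an estimate with an $\varepsilon$-loss.} We show that for measurable $E\subseteq\TT$,
\begin{equation}\label{step1}
\int_E|F|^2\lessapprox N^{\gamma_2-1}(N|E|)^{1-2/r_*}.
\end{equation}
First, if $E'$ lies in an arc of length $1/H$, then
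\begin{equation}\label{arc}
\int_{E'}\Big|\sum_{X\le m\le2X}b_me(\lfloor m^c\rfloor\xi)\Big|^2d\xi\lessapprox\frac XN(N|E'|)^{1-2/r_*}\|b\|_2^2.
\end{equation}
Indeed, after modulating $b$ we may assume that $E'\subseteq[0,1/H]$. Expanding $e(-\{m^c\}\xi)$ in its power series reduces \eqref{arc} to the same estimate with $m^c$ in place of $\lfloor m^c\rfloor$. That estimate is \eqref{Qcrit} with $\alpha=c$ and $t=cX^c\xi$.

Now let $g\in L^2(\TT)$ be supported on $E$. Partition $\TT$ into $H$ equal arcs and write $g=\sum_ig_i$ accordingly. Let $\eta\ge1_{[-1,1]}$ be a Schwartz function with Fourier support in $[-1,1]$. By Poisson summation, $\sum_j\eta(j/H)e(j\xi)$ vanishes for $\|\xi\|>1/H$. Thus each $g_i$ interacts with $O(1)$ others in the middle sum below, and
\[
\sum_{n\in S}|\check g(n)|^2\le\sum_{m,j}\eta(j/H)\big|\check g(\lfloor m^c\rfloor+j)\big|^2
\lesssim\sum_{i,j}\eta(j/H)\sum_m\big|\check g_i(\lfloor m^c\rfloor+j)\big|^2.
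\]
By the dual form of \eqref{arc}, this is $\lessapprox HXN^{-1}(N|E|)^{1-2/r_*}\|g\|_2^2$. Duality gives \eqref{step1}.

\emph{Step 2: removing the loss.} For the largest values of $F$ we use the Tomas--Stein comparison, as in \cite{Mirek,KMT,Das,SDP}. We need two known results. By \cite[Section 4]{SDP}, for $1<c<2$ and uniformly in $\xi$,
\begin{equation}\label{PSF}
\sum_{n\in\NN_c\cap[N]}cn^{1-1/c}e(n\xi)=\sum_{n\in[N]}e(n\xi)+O(N^{3/2-1/c}\log N).
\end{equation}
Next, let $\chi=(\gamma_1-1/2)/6$ and $R=\lfloor N^\chi\rfloor$. Green and Tao \cite[Propositions 3.1 and 4.2]{GT} construct a function $\beta\ge0$ on $\ZZ$ with the following properties. It satisfies $\beta(p)\gtrsim\log R$ for primes $p>R$. It is a trigonometric polynomial whose coefficients have $\ell^1$ norm $O(R^4)$. Finally, in dual form, for every $s>2$,
\begin{equation}\label{GT}
\sum_{n\in[3N]}\beta(n)|\check g(n)|^2\lesssim N^{1-2/s}\|g\|_{s'}^2.
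\end{equation}
We use this $\beta$ for the primes. For the set $B$ we take $\beta=1$, and then \eqref{GT} follows from the H\"older and Hausdorff--Young inequalities.

Let $\nu$ and $\nu'$ be the convolutions of the uniform probability measure on $\{-H,\dots,H\}$ with the functions
\[
cn^{1-1/c}1_{\NN_c\cap(N/4,2N]}(n)\qquad\text{and}\qquad1_{(N/4,2N]}(n),
\]
respectively. Then $\nu'\le1_{[3N]}$, and $1_S\lesssim(D/N)\nu\beta$ by \eqref{repr}. By \eqref{PSF}, the Fourier transform of $(\nu-\nu')\beta$ is $O(R^4N^{1-6\chi}\log N)=O(N^{1-\chi})$. Hence
\[
\sum_{n\in S}|\check g(n)|^2\lesssim D\big(N^{-2/s}\|g\|_{s'}^2+N^{-\chi}\|g\|_1^2\big).
\]
By H\"older's inequality and duality,
\begin{equation}\label{step2}
\int_E|F|^2\lesssim\frac DN\Big((N|E|)^{1-2/s}+N^{1-\chi}|E|\Big).
\end{equation}

Let $E=\{|F|^2>D/Y\}$ and $s>r_*$. If $0<Y\le c_0N^\chi$, the last term of \eqref{step2} can be absorbed, and we get $N|E|\lesssim Y^{s/2}$. If $Y>c_0N^\chi$, then \eqref{step1} gives $N|E|\lessapprox Y^{r_*/2}$, and so again $N|E|\lesssim Y^{s/2}$. We integrate this bound, taking $s\in(r_*,r)$ for $Y\ge1$ and $s>r$ for $Y<1$. This proves i).

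\emph{Step 3: sharpness.} The upper bound in ii) follows from i), and from interpolation between $2$ and exponents slightly larger than $r_*$. Constant coefficients and $|\xi|\le c_0/N$ give the first lower bound.

For the second we adapt Bourgain's example. Some range $(N'/2,N']$ with $N'\le N$ contains $N^{\gamma_2-o(1)}$ elements of $A$. By \eqref{repr} this forces $N'=N^{1-o(1)}$, so we may assume that $N'=N$. Split the $m$ in \eqref{repr} into blocks of length $L=\lfloor X^{1-\tau/2}\rfloor$. One block, starting at $m_0$ say, accounts for a set $A'\subseteq A\cap(N/2,N]$ with $|A'|\ge N^{-o(1)}HL$. Since $X^{c-2}L^2\lesssim H$, each $n\in A'$ has the form
\[
n=m_0^c+l\omega+O(H),\qquad l\in\ZZ,\quad0\le l<L,\quad\omega=cm_0^{c-1}.
\]
Thus $|\sum_{n\in A'}e(n\xi)|\gtrsim|A'|$ whenever $0\le\xi\le c_0/H$ and $\|\omega\xi\|\le c_0/L$. These $\xi$ form a set of measure $\gtrsim(HL)^{-1}$, because $\omega/H\simeq X^{\tau-1}$ is large. The supremum in ii) is therefore at least $N^{-o(1)}(HL)^{1/2-1/r}$. As $HL\simeq N^{\gamma_2-\tau\gamma_1/2}$, the proof is complete.
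\end{proof}

\begin{proof}[Proof of Theorem~\ref{T3}]
By Theorem~\ref{T2} and the hypothesis on $A$, the left side is $\lesssim N^{-1/r}|A\cap[N]|$. The arc $|\xi|\le1/(10N)$ shows that the right side is $\gtrsim N^{-1/r}|A\cap[N]|$.
\end{proof}

\section{Sets meeting few cells}\label{S3}
We begin by counting the arithmetic progressions that have many terms in a given set. For $A\subseteq\RR$ and $y>0$ let
\[
\cN_A(x,y)=\#\{\,j\in\ZZ:x+jy\in A\,\}.
\]
This function has period $y$ in $x$. Fix $b\ge4$ and let $\Omega=\{(x,y):1/b\le y\le b,\ 0\le x<y\}$.

\begin{lemma}\label{rich}
Let $0<\delta\le1\le P$, and let $A\subseteq[-bP,bP]$ be a nonempty union of dyadic intervals of length $\delta$. Let $\ell$ be the number of powers of $2$ in $[\delta,P]$. There is a constant $C_b$ such that for all $k\ge C_b\ell(1+|A|)$,
\[
\big|\{(x,y)\in\Omega:\cN_A(x,y)\ge k\}\big|\lesssim_b\ell^6\,\frac{P|A|^2}{k^4}.
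\]
\end{lemma}

\begin{proof}
We first record a variance bound. For a bounded measurable set $E$, Parseval's identity and the substitution $\xi=n/y$ give
\begin{equation}\label{var}
\int_\Omega\Big|\cN_E-\frac{|E|}y\Big|^2=\sum_{n\ne0}\int_{1/b}^b\big|\widehat{1_E}(n/y)\big|^2\frac{dy}y
\le\int_\RR\big|\widehat{1_E}(\xi)\big|^2\,\frac{\#\{1\le n\le b|\xi|\}}{|\xi|}\,d\xi\le b|E|.
\end{equation}

Put $C_1=1+2b^2$, $C_2=2b(2C_1+1)$ and $C_b=2C_2$. Since $\cN_A\le C_1P$, we may assume that $k\le C_1P$. Let
\[
k'=k/\ell\ge2,\qquad\kappa=C_2|A|/k'<1/2.
\]
Consider the maximal dyadic intervals $Q$ with $|A\cap Q|>\kappa|Q|$. They cover $A$, and $|A\cap Q|\le2\kappa|Q|$ by maximality. Each has length at least $\delta$, and their total length is at most $|A|/\kappa\le P$. Let $A_d$ be the part of $A$ covered by those of length $d$. If $\cN_A\ge k$ at a point, then $\cN_{A_d}\ge k'$ there for one of the $\ell$ possible values of $d$.

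Fix $d$, and let $E$ be the $C_1d$-neighbourhood of the union of the maximal intervals of length $d$. Then
\[
|E|\le(2C_1+1)|A|/\kappa=k'/(2b),
\]
so $|E|/y\le k'/2$ on $\Omega$. Wherever $\cN_E\ge k'$ we thus have $\cN_E\le4(\cN_E-|E|/y)^2/k'$. By \eqref{var},
\begin{equation}\label{coarse}
\int_\Omega\cN_E1_{\{\cN_E\ge k'\}}\le2.
\end{equation}

Let $\Omega'=[0,bP]\times[1/b,b]$. If a nonnegative function has period $y$ in $x$, its integral over $\Omega'$ is comparable to $P$ times its integral over $\Omega$. Partition $\Omega'$ into boxes $\Gamma$ with width in $[d/2,d]$ and height in $[d/(2P),d/P]$. Let $S_\Gamma$ be the set of $j$ such that $x+jy\in A_d$ for some $(x,y)\in\Gamma$.

Every $j\in S_\Gamma$ satisfies $|j|\le2b^2P$, so on $\Gamma$ the quantity $x+jy$ stays in an interval of length $C_1d$. This interval lies in $E$ and meets $A_d$ in measure $O(\kappa d)$. In particular $|S_\Gamma|\le\cN_E$ throughout $\Gamma$. The map $(x,y)\mapsto(x+jy,x+j'y)$ has Jacobian $|j-j'|$, and hence
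\[
\int_\Gamma\cN_{A_d}(\cN_{A_d}-1)\lesssim\sum_{\substack{j,j'\in S_\Gamma\\ j\ne j'}}\frac{(\kappa d)^2}{|j-j'|}
\lesssim\ell\kappa^2d^2|S_\Gamma|\lesssim\ell\kappa^2P\int_\Gamma\cN_E.
\]
If $\cN_{A_d}\ge k'$ somewhere in $\Gamma$, then $\cN_E\ge|S_\Gamma|\ge k'$ on all of $\Gamma$. We sum over these boxes, return to $\Omega$ and use \eqref{coarse}. This gives
\[
k'^2\big|\{(x,y)\in\Omega:\cN_{A_d}(x,y)\ge k'\}\big|\lesssim\ell\kappa^2P.
\]
Substituting the value of $\kappa$ and summing over $d$ proves the lemma.
\end{proof}

From now on, unless we say otherwise,
\[
X\le T\le X^{12/11},\qquad P=T/X,\qquad h=T^{1/2}.
\]
A \emph{cell} is an interval $[ih,(i+1)h)$ with $i\in\ZZ$ and $0\le i\le h$.

\begin{lemma}\label{sparse}
Suppose that $W$ is contained in the union of $M\ge1$ cells, and that $|W\cap J|\le\mu$ for every cell $J$. Then
\[
\cQ(W)\lessapprox X+Mh+h(XM\mu)^{1/3}.
\]
\end{lemma}

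\begin{proof}
It suffices to find at least $M/2$ of the cells such that the part of $W$ inside them obeys this bound. We can then repeat the argument on the remaining cells, $O(\log X)$ times in all. Let $A\subseteq[0,2T]$ be the union of the $M$ cells.

\emph{Step 1: linearization.} Split the integers of $[X,2X]$ into consecutive blocks $I$ of length $L=\lfloor X/h\rfloor$, the last of which may be shorter. Let $n_I$ be the first element of $I$, and put $\varphi_I=\varphi(n_I/X)$ and $\omega_I=\varphi'(n_I/X)/X$. For $n\in I$,
\[
\varphi(n/X)=\varphi_I+(n-n_I)\omega_I+\rho_n,\qquad|\rho_n|\lesssim1/T.
\]
Expanding $e(t\rho_n)$ in powers of $(t/T)(T\rho_n)$, we see that it is enough to treat
\[
\tilde f(t)=\sum_Ie(t\varphi_I)g_I(t\omega_I),\qquad g_I(\theta)=\sum_{n\in I}a_ne((n-n_I)\theta),\qquad\|a\|_2=1.
\]
Define
\[
G_I(t)=\sum_{i\ge0}\frac{(h\omega_I)^{2i}}{i!}\big|g_I^{(i)}(t\omega_I)\big|^2.
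\]
This function has period $1/\omega_I\simeq X$. Since $Lh\omega_I\lesssim1$, Parseval's identity gives
\begin{equation}\label{mass}
\sum_I\int_0^{1/\omega_I}G_I\lesssim X.
\end{equation}

For a family $\mathcal I$ of blocks, let $\tilde f_{\mathcal I}$ be the corresponding part of $\tilde f$. If $t$ and $t_0$ lie in the same cell $J$, then Taylor's formula and the Cauchy--Schwarz inequality give
\[
|\tilde f_{\mathcal I}(t)|^2\lesssim\sum_{i\ge0}\frac1{i!}\Big|\sum_{I\in\mathcal I}(h\omega_I)^ig_I^{(i)}(t_0\omega_I)e(t\varphi_I)\Big|^2.
\]
The $\varphi_I$ are separated by $\gtrsim1/h$. By \eqref{MVT} and by Cauchy--Schwarz, respectively,
\begin{equation}\label{local}
\int_J|\tilde f_{\mathcal I}|^2\lesssim h\sum_{I\in\mathcal I}G_I(t_0),\qquad
\int_{W\cap J}|\tilde f_{\mathcal I}|^2\lesssim\mu|\mathcal I|\sum_{I\in\mathcal I}G_I(t_0).
\end{equation}
Both bounds hold for every $t_0\in J$ and every $\mathcal I$, so $\mathcal I$ may depend on $t_0$.

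\emph{Step 2: counting rich blocks.} Let $k_I(t)=\cN_A(t,1/\omega_I)\lesssim P$. If $G\ge0$ has period $1/\omega_I$, then
\begin{equation}\label{unfold}
\int_AG=\int_0^{1/\omega_I}Gk_I.
\end{equation}
With $C$ large, put
\[
k_0=C(\log X)(1+Mh/X)+(M\mu P^2/h)^{1/3}.
\]
Let $k$ run over the $O(\log X)$ numbers $2^ik_0\lesssim P$ with $i\ge0$, and define $\mathcal I_k(t)=\{I:k\le k_I(t)<2k\}$. We claim that
\begin{equation}\label{avg}
\frac1{|A|}\int_A|\mathcal I_k(t)|\,dt\lessapprox\frac{MP^2}{k^3}.
\end{equation}

The numbers $y_I=1/(X\omega_I)$ lie in $[2/b,b/2]$ for some $b=b(\alpha)\ge4$. They are separated by $\gtrsim1/h$, since $\alpha\ne1$. Let $\delta$ be the power of $2$ in $(h/(2X),h/X]$. Let $A^+$ be the union of the dyadic intervals of length $\delta$ that meet the $\delta$-neighbourhood of $X^{-1}A$. Then $|A^+|\lesssim Mh/X$.

For $0\le x<y_I$, only indices $|j|\lesssim P$ contribute to $k_I(Xx)$. Since $P/h=h/X$, it follows that
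\[
k_I(Xx)\le\cN_{A^+}(x,y)\qquad\text{whenever }|y-y_I|\le c_0/h.
\]
These ranges of $y$ are disjoint for different $I$, and $[0,y_I)$ is covered by two periods of length $y$. So \eqref{unfold} and Lemma~\ref{rich} give
\begin{align*}
\int_A|\mathcal I_k(t)|\,dt&\le2kX\sum_I\big|\{0\le x<y_I:k_I(Xx)\ge k\}\big|\\
&\lesssim kXh\,\big|\{(x,y)\in\Omega:\cN_{A^+}(x,y)\ge k\}\big|
\lessapprox kXh\,\frac{P(Mh/X)^2}{k^4}.
\end{align*}
Dividing by $|A|=Mh$ proves \eqref{avg}.

\emph{Step 3: conclusion.} Call $t_0\in A$ good if, for every $k$, the number $|\mathcal I_k(t_0)|$ is at most $C\log X$ times the left side of \eqref{avg}. By Markov's inequality, at least three quarters of $A$ is good. Thus there are at least $M/2$ cells in which the good points have measure at least $h/2$. Let $W'$ be the part of $W$ in these cells.

Let $J$ be one of them and let $t_0\in J$ be good. Apply the first bound in \eqref{local} to $\{I:k_I(t_0)<k_0\}$, and the second to each $\mathcal I_k(t_0)$. We obtain
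\[
\int_{W\cap J}|\tilde f|^2\lessapprox h\sum_{I:\,k_I(t_0)<k_0}G_I(t_0)+\sum_k\frac{\mu MP^2}{k^3}\sum_{I:\,k_I(t_0)<2k}G_I(t_0).
\]
By \eqref{unfold} and \eqref{mass}, we have $\sum_I\int_AG_I1_{\{k_I<K\}}\lesssim KX$ for every $K>0$. Averaging over good $t_0\in J$ and summing over $J$, we conclude that
\[
\int_{W'}|\tilde f|^2\lessapprox Xk_0+X\sum_k\frac{\mu MP^2}{hk^2}\lesssim Xk_0.
\]
Since $X(M\mu P^2/h)^{1/3}=h(XM\mu)^{1/3}$, this is the required bound.
\end{proof}

\section{Proof of Main Lemma}\label{S4}
Lemma~\ref{sparse} would give the Main Lemma if the term $Mh$ were absent. When that term dominates, $\mu$ is small, and we gain from oscillation instead.

We use the decoupling theorem of Bourgain and Demeter \cite{BD} in the following form. Partition $[0,1]$ into intervals $\theta$ of length $\simeq K^{-1/2}$. If each $G_\theta\in L^6(\RR^2)$ has Fourier support within distance $1/K$ of $\{(x,x^2):x\in\theta\}$, then for every $\eta>0$,
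\begin{equation}\label{dec}
\Big\|\sum_\theta G_\theta\Big\|_6^2\lesssim_\eta K^\eta\sum_\theta\|G_\theta\|_6^2.
\end{equation}
The next lemma is a case of variable coefficient decoupling; see \cite{BHS,ILX}. To make its uniformity clear, we derive it from \eqref{dec} by the iteration of Pramanik and Seeger \cite{PrS}.

\begin{lemma}\label{vc}
Let $\mathcal D\subseteq\RR^2$ be a rectangle and $I$ an interval, with side lengths $\simeq1$. Let $\Psi(y,s)$ be real and smooth on a neighbourhood of $\mathcal D\times I$ of fixed size. Suppose that on this neighbourhood its derivatives of each positive order are $O(1)$, and
\[
\big|\det(\nabla_y\partial_s\Psi,\nabla_y\partial_s^2\Psi)\big|\gtrsim1.
\]
Let $\lambda\ge1$, and suppose that $S\subseteq I$ meets every interval of length $\lambda^{-1/2}$ in measure at most $\sigma$. Then
\[
\Big\|\int_Se(\lambda\Psi(y,s))\,ds\Big\|_{L^6_y(\mathcal D)}^2\lesssim_\varepsilon\lambda^{\varepsilon-1/3}|S|\,\sigma^{2/3}.
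\]
\end{lemma}

\begin{proof}
We may assume that $\lambda$ is large. By a partition of unity, we may insert a smooth cutoff $\zeta(y)$ supported in a small ball of fixed radius. For each $s_0$, the map $y\mapsto(\partial_s\Psi,\partial_s^2\Psi)(y,s_0)$ is a diffeomorphism on this ball, with uniform bounds. For an interval $\omega$ write
\[
F_\omega(y)=\zeta(y)\int_{S\cap\omega}e(\lambda\Psi(y,s))\,ds.
\]
Fix a small $\eta>0$ and let $K=\lambda^\eta$.

Let $\omega=[s_0,s_0+\rho]\subseteq I$ with $K\lambda^{-1/2}\le\rho\le K^{-2}$. In the coordinates
\[
v=\big(\lambda\rho\,\partial_s\Psi(y,s_0),\ \tfrac12\lambda\rho^2\partial_s^2\Psi(y,s_0)\big),
\]
whose Jacobian is $\simeq\lambda^2\rho^3\ge1$, we have
\[
\lambda\Psi(y,s_0+\rho x)=\lambda\Psi(y,s_0)+v_1x+v_2x^2+\lambda\rho^3\mathcal E(y,x),\qquad0\le x\le1.
\]
Here $\mathcal E$ has bounded derivatives. Each derivative in $v$ of a function of $y$ gains a factor $(\lambda\rho^2)^{-1}\le K^{-2}$. Since also $\rho\le K^{-2}$, the $v$-derivatives of order $k$ of
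\[
A_x(v)=\zeta(y)e(\lambda\rho^3\mathcal E(y,x))
\]
are $O_k(K^{-2k})$. The support of $A_x$ has measure $O(\lambda^2)$, so $|\widehat{A_x}(\xi)|\lesssim_k\lambda^2(K^2|\xi|)^{-k}$. By the Hausdorff--Young inequality, truncating $\widehat{A_x}$ to $|\xi|\le1/K$ changes $A_x$ by $O_\eta(\lambda^{-10})$ in $L^6$. We may therefore apply \eqref{dec} in the variable $v$. If $\omega$ is split into $\lceil K^{1/2}\rceil$ equal intervals $\omega'$, we get
\begin{equation}\label{onestep}
\|F_\omega\|_6^2\lesssim_\eta K^\eta\sum_{\omega'}\|F_{\omega'}\|_6^2+\lambda^{-10}|S\cap\omega|^2.
\end{equation}

Split $I$ into $O(K^2)$ equal intervals of length at most $K^{-2}$ by the triangle inequality. Then apply \eqref{onestep} until the length falls below $K\lambda^{-1/2}$, which takes $O(1/\eta)$ steps. We obtain
\[
\|F_I\|_6^2\lesssim_\eta K^{O(1)}\Big(\sum_\omega\|F_\omega\|_6^2+\lambda^{-10}|S|^2\Big),
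\]
where the exponent $O(1)$ is absolute and the $\omega$ partition $I$ into intervals of length at most $K\lambda^{-1/2}$.

For $s,s'$ in such an $\omega$, the function $\Psi(\cdot,s)-\Psi(\cdot,s')$ has gradient of size $\simeq|s-s'|$ and higher derivatives $O(|s-s'|)$. Integration by parts bounds the kernel of $\|F_\omega\|_2^2$ by $O((1+\lambda|s-s'|)^{-2})$, so $\|F_\omega\|_2^2\lesssim\lambda^{-1}|S\cap\omega|$. Also $\|F_\omega\|_\infty\lesssim|S\cap\omega|$. Hence
\[
\|F_\omega\|_6^2\lesssim\lambda^{-1/3}|S\cap\omega|^{5/3}\lesssim\lambda^{-1/3}|S\cap\omega|(K\sigma)^{2/3}.
\]
The term $\lambda^{-10}|S|^2$ is acceptable because $|S|\lesssim\min\{1,\lambda^{1/2}\sigma\}$. Taking $\eta$ small completes the proof.
\end{proof}

\begin{lemma}\label{op}
Fix $\vartheta\ne2$. Let $\psi$ be a real function with $\psi'(z)=O(1)$ and $\psi''(z)=\kappa z^{\vartheta-2}$ on $[1/8,8]$, where $|\kappa|\simeq1$. Let $X\lesssim U\lesssim T$, and let $I_1,I_2$ be intervals of length $U/100$ with $I_1-I_2\subseteq[U/4,4U]$. Suppose that $W\subseteq[0,T]$ and $|W\cap J|\le\mu\le T^{1/3}$ for every cell $J$. Then the operator $V\colon L^2(W\cap I_2)\to L^2(W\cap I_1)$ with kernel $e\big(U\psi(\frac{t-s}U)\big)$ satisfies
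\[
\|V\|^4\lessapprox\mu^3U^3T^{-7/6}.
\]
\end{lemma}

\begin{proof}
Put $\varrho=\mu/h\le h^{-1/3}$. Then $|W\cap I|\lesssim\varrho(|I|+h)$ for every interval $I$, and the required bound reads $\|V\|^4\lessapprox\varrho^3U^3h^{2/3}$. Estimating $VV^*$ by its Hilbert--Schmidt norm, we have
\[
\|V\|^4\le\iint_{(W\cap I_1)^2}|E(t_1,t_2)|^2dt_1dt_2,
\]
where
\[
E(t_1,t_2)=\int_{W\cap I_2}e\Big(U\psi\Big(\frac{t_1-s}U\Big)-U\psi\Big(\frac{t_2-s}U\Big)\Big)ds.
\]
The pairs with $|t_1-t_2|\le h$ contribute $\lesssim\varrho^2Uh(\varrho U)^2\le\varrho^3U^3h^{2/3}$.

By symmetry it remains to treat the regions $\lambda\le t_1-t_2\le2\lambda$, where $\lambda=2^ih\le U/100$ and $i\ge0$. Write $t_2=Uy_1$, $t_1=t_2+\lambda y_2$ and $\delta=\lambda/U$, so that $1\le y_2\le2$. With $S=U^{-1}(W\cap I_2)$,
\[
E=U\int_Se(\lambda\Psi(y,s))\,ds,\qquad\Psi(y,s)=\int_0^{y_2}\psi'(y_1-s+\delta z)\,dz.
\]
The derivatives of $\Psi$ are bounded uniformly in $\delta$. Let $z_2=y_1-s$ and $z_1=z_2+\delta y_2$. Then $\nabla_y\Psi=\big((\psi'(z_1)-\psi'(z_2))/\delta,\ \psi'(z_1)\big)$, and therefore
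\begin{align*}
\big|\det(\nabla_y\partial_s\Psi,\nabla_y\partial_s^2\Psi)\big|
&=\frac{|\psi''(z_2)\psi'''(z_1)-\psi''(z_1)\psi'''(z_2)|}\delta\\
&=|\vartheta-2|\,\frac{y_2|\psi''(z_1)\psi''(z_2)|}{z_1z_2}\simeq1.
\end{align*}
So Lemma~\ref{vc} applies, with $|S|\lesssim\varrho$ and $\sigma\simeq\varrho(\lambda^{-1/2}+h/U)$.

The pairs in $(W\cap I_1)^2$ under consideration have measure $\lesssim\varrho^2U\lambda$, and $dt_1dt_2=U\lambda\,dy$. By H\"older's inequality, their contribution is
\[
\lessapprox(\varrho^2U\lambda)^{2/3}(U\lambda)^{1/3}U^2\lambda^{-1/3}\varrho\,\sigma^{2/3}
\simeq\varrho^3U^3\big(\lambda^{1/2}+\lambda h/U\big)^{2/3}\lesssim\varrho^3U^3h^{2/3}.
\]
There are $O(\log X)$ values of $\lambda$, so the lemma follows.
\end{proof}

We now relate $\cQ$ to these operators. Let $w\ge1_{[1,2]}$ be smooth and supported in $[1/2,3]$. By duality, $\cQ(W)$ is at most the norm on $L^2(W)$ of the operator with kernel $\cK(t-s)$, where
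\[
\cK(u)=\sum_nw(n/X)e(u\varphi(n/X))=X\sum_{m\in\ZZ}\int w(x)e(u\varphi(x)-mXx)\,dx.
\]
Note that $\cK(-u)=\overline{\cK(u)}$. For $|u|\le c_0X$, integration by parts gives $|\cK(u)|\lesssim X(1+|u|)^{-2}$.

Next let $U\gtrsim X$ and $u=Uz$ with $z\in[1/2,2]$. The terms with $m\notin[U/(CX),CU/X]$ contribute $O(1/U)$, again by integration by parts. Each of the other $O(U/X)$ terms has the nondegenerate critical point
\[
x_m(z)=\Big(\frac{Uz}{mX}\Big)^\vartheta,\qquad\vartheta=\frac1{1-\alpha}.
\]
Stationary phase, with an error $O(XU^{-3/2})$ for each $m$, gives
\begin{equation}\label{Bprocess}
\cK(Uz)=XU^{-1/2}\sum_{m\simeq U/X}b_m(z)e(U\psi_m(z))+O(U^{-1/2}).
\end{equation}
Here the $b_m$ and their derivatives are uniformly bounded, and $\psi_m(z)=z\varphi(x_m(z))-(mX/U)x_m(z)$. Differentiating, we find
\[
\psi_m'(z)=\varphi(x_m(z)),\qquad\psi_m''(z)=\vartheta\Big(\frac U{mX}\Big)^{\vartheta-1}z^{\vartheta-2}.
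\]
Since $\alpha\ne1/2$, we have $\vartheta\ne2$, so Lemma~\ref{op} applies to every $\psi_m$.

These estimates also show that $|\cK(u)|\lesssim X(1+|u|)^{-2}+T^{1/2}$ for $|u|\le T$ and any $T\ge X$. Schur's test then gives the last bound in \eqref{classical}.

\begin{lemma}\label{spread}
Suppose that $W\subseteq[0,T]$ and $|W\cap J|\le\mu\le T^{1/3}$ for every cell $J$. Then for every $1\le\Lambda\le P$,
\[
\cQ(W)\lessapprox T\Big(\Lambda^{-1}+\big(\mu^3X\Lambda T^{-7/6}\big)^{1/4}\Big).
\]
\end{lemma}

\begin{proof}
Let $W'$ be the part of $W$ in an interval of length $X\Lambda$. By a smooth partition of unity, split $\cK$ into a piece supported on $|u|\le c_0X$ and pieces supported on $U/2\le|u|\le2U$, with $U\gtrsim X$ dyadic. Only $U\lesssim X\Lambda$ matter for $W'$. The first piece and the error terms in \eqref{Bprocess} have total $L^1$ norm $O(X)$, so they contribute $O(X)$ to $\cQ(W')$.

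Fix $U$, $m$ and the sign of $u$, which we may take to be positive. Partition $\RR$ into intervals of length $U/100$. Each of them interacts with $O(1)$ others, and every interacting pair satisfies the hypothesis of Lemma~\ref{op}. On such a pair, expand the product of $b_m$ and the cutoff as a Fourier integral. This writes the operator as a superposition, of total mass $O(1)$, of copies of $V$ composed with modulations. Summing over $m$ and $U$, we get
\begin{align*}
\cQ(W')&\lessapprox X+\sum_{U\lesssim X\Lambda}\frac UX\cdot XU^{-1/2}\big(\mu^3U^3T^{-7/6}\big)^{1/4}\\
&\lesssim X+X\Lambda\big(\mu^3X\Lambda T^{-7/6}\big)^{1/4}.
\end{align*}
The set $W$ is covered by $O(P/\Lambda)$ such sets $W'$, and the lemma follows.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{ML}]
By translation we may assume that $W\subseteq[0,T]$. The cells with $|W\cap J|\le1/T$ contribute $O(X)$ in total, by the first bound in \eqref{classical}. The remaining cells fall into $O(\log X)$ classes according to the dyadic size of $|W\cap J|$. We may thus assume that $W$ lies in $M$ cells, each satisfying $\mu/2<|W\cap J|\le\mu$. Put $\Delta=Ph/(M\mu)$. Then
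\[
T^{1/2}(X|W|)^{1/3}\simeq h(XM\mu)^{1/3}=T\Delta^{-1/3}.
\]
If $\Delta\le1$, the bound $\cQ(W)\lesssim T$ suffices. Otherwise let $\Lambda=\min\{P,\Delta^{1/3}\}$. We must show that $\cQ(W)\lessapprox T/\Lambda$.

If $M\le h/\Lambda$, then $Mh\le T/\Lambda$, and Lemma~\ref{sparse} gives the result.

If $M>h/\Lambda$, then $\mu\le P\Lambda/\Delta\le P\Lambda^{-2}\le T^{1/3}$. Since $P\le X^{1/11}$,
\[
\mu^3X\Lambda T^{-7/6}\le P^{11/6}X^{-1/6}\Lambda^{-5}\le\Lambda^{-4}.
\]
Lemma~\ref{spread} now gives $\cQ(W)\lessapprox T/\Lambda$, as required.
\end{proof}

\end{document}
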